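\documentclass[10pt]{amsart}
\usepackage{amssymb,bm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\kk}{{\bm{k}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\alb}{\mathrm{alb}}
\newcommand{\Uni}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{BigThm}{Theorem}
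\numberwithin{equation}{subsection}
\renewcommand{\theBigThm}{\Alph{BigThm}}

\begin{document}

\title{Complex multiplication cycles and modular forms on $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G35, 11G15, 11G40, 11F27, 11F30}
\keywords{Shimura varieties, complex multiplication, Gross--Kohnen--Zagier theorem, exceptional groups}

\begin{abstract}
We study the classes of complex multiplication cycles in the Albanese variety of a Shimura variety of type $\Uni(n-1,1)$. The main result is a Gross--Kohnen--Zagier theorem for an exceptional group.

We begin by showing, for every $n\ge 3$, that the class of a CM cycle detects simple zeros of Hecke $L$-functions of its CM field. We then turn to Picard modular surfaces, where the CM cycles are indexed by binary cubic forms. We prove that their classes are the Fourier coefficients of a cusp form of weight one on $G_2$, with values in the Mordell--Weil group of the Albanese variety.

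Finally we determine which coefficients are nonzero. For a Hecke character $\mu$ and a totally real cubic field $F$, the condition is that $L(s,\mu)$ have a simple central zero and that its twist by the two dimensional Artin representation of $F$ have none.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\kk\subset\C$ is an imaginary quadratic field of arbitrary discriminant, and $V$ is a Hermitian space over $\kk$ of signature $(n-1,1)$ with $n\ge 3$. We write $\cD$ for the ball of negative lines in $V_\R$, and $X_V$ for the tower of Shimura varieties attached to $\Uni(V)$.

\subsection{CM cycles and the Albanese variety}

Suppose that a totally real \'etale algebra $F$ of degree $n$ acts faithfully on $V$ by self-adjoint endomorphisms. Put $K=\kk\otimes_\Q F$, and let $T\subset \Uni(V)$ be the torus of elements of $K$ of relative norm one. It has a unique fixed point $z\in\cD$, and the points $[z,t]$ with $t\in T(\A_f)$ form a \emph{CM cycle} on $X_V$.

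Howard \cite{H1,H2} intersected integral models of such cycles with the Kudla--Rapoport divisors, and found the Fourier coefficients of the derivative of an Eisenstein series. In that work the CM cycle is fixed and the divisors vary. The modularity of the generating series of Kudla--Rapoport cycles has since been established, for arithmetic divisors in \cite{BHKRY,ES} and in Chow groups of all codimensions in \cite{Raum}. Here we put to the CM cycles themselves the two questions that were answered for modular curves by Gross--Zagier and Gross--Kohnen--Zagier \cite{GKZ}. When is the class of a CM cycle nonzero? As $F$ varies, are these classes the coefficients of a modular form?

The role of the Jacobian is played by the Albanese variety of the toroidal compactification. In this paper $\mu$ always denotes a unitary Hecke character of $\kk$ with $\mu_\infty(z)=(z/|z|)^{\pm1}$ whose restriction to $\A^\times$ is the quadratic character $\eta$ of $\kk/\Q$. It determines a newform of weight two and trivial character, and so an abelian variety $A_\mu$ over $\Q$. The Albanese variety is built from the $A_\mu$ \cite{GR,Liu}. The part of its cohomology belonging to $\mu$ is spanned by theta series $\omega_\phi$, where $\phi$ runs through certain Weil representations $\cW_{\mu,\delta}(V)$ of $\Uni(V)(\A_f)$. The class of the CM cycle is recorded by the sums $\cP_F(\omega_\phi)$ of the abelian integrals of the $\omega_\phi$ over its points, taken modulo periods. Precise definitions are in Section \ref{s:albanese}. Write $\mu_K=\mu\circ \mathrm{N}_{K/\kk}$.

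\begin{BigThm}\label{A}
Suppose $F$ is a field. The map $\phi\mapsto\cP_F(\omega_\phi)$ is nonzero if and only if $\cW_{\mu,\delta}(V)$ has a nonzero $T(\A_f)$-invariant linear form and $L(s,\mu_K)$ has a simple zero at $s=1/2$.
\end{BigThm}

\subsection{The generating series}

Now let $n=3$ and $H=\mathrm{PU}(V)$. For a neat compact open subgroup $U\subset H(\A_f)$, let $S_U$ be the Picard modular surface over $\kk$ with complex points $H(\Q)\backslash \cD\times H(\A_f)/U$. Let $S_U^*$ be its toroidal compactification, and $\Alb_U$ the Albanese variety of $S_U^*$. The Albanese map on cycles of degree zero has a unique Hecke equivariant extension
\[
\alb: Z_0(S_U(\C))\otimes\C\to \Alb_U(\C)\otimes_\Z\C .
\]

Let $J$ be the space of self-adjoint endomorphisms of $V$, on which $H$ acts by conjugation. If $x\in J$ has three distinct real eigenvalues then exactly one of its eigenlines is negative, and this line $z(x)\in\cD$ is a CM point. For $a\in\Q^\times$ put
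\[
w(a,x)=(a,\ ax,\ ax^\#,\ a\det x),
\]
where $x^\#$ is the adjugate of $x$. As weights for our cycles we use the vectors $\Phi$ in the finite part $\Pi_f$ of the minimal representation of the quasi-split group of type $E_6$ attached to $\kk$. Such a vector has a value $\Phi(w(a,x))\in\C$ for every $x\in J(\A_f)$; see Section \ref{ss:minimal}. If $\Phi$ is fixed by $U$, and $f=as^3+bs^2t+cst^2+dt^3$ is an irreducible rational cubic form with real roots, define
\begin{equation}\label{cycle}
\cX(f,\Phi)=\sum_{(x,h)}\Phi\big(w(a,h^{-1}x)\big)\cdot[z(x),h].
\end{equation}
The sum is over the $H(\Q)$-orbits of pairs in $J\times H(\A_f)/U$ with $a\det(s+tx)=f(s,t)$. The elements $1$, $ax$, $ax^\#$ are a basis of the cubic ring $R_f$ of an integral form $f$. So at the primes where $\Phi$ is spherical, (\ref{cycle}) counts abelian threefolds with complex multiplication by $\mathcal O_\kk\otimes R_f$.

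Modular forms on the split group $G_2$ were introduced by Gan--Gross--Savin \cite{GGS}. We use the definition of Pollack \cite[Definition 1.1.1]{P1}, which allows weight one. Their Fourier coefficients are indexed by binary cubic forms.

\begin{BigThm}\label{B}
For every $\Phi\in\Pi_f^U$ there is a cuspidal modular form $\cF_\Phi$ of weight one on $G_2$, with values in $\Alb_U(\kk)\otimes\C$, whose $f$-th Fourier coefficient is $\alb(\cX(f,\Phi))$ if $f$ is irreducible with real roots, and is zero otherwise.
\end{BigThm}

We know of no earlier generating series of points on an abelian variety that is modular on an exceptional group.

\subsection{The nonzero coefficients}

For a cubic field $F$, let $\rho_F$ be the two dimensional Artin representation with $\zeta_F(s)=\zeta(s)L(s,\rho_F)$.

\begin{BigThm}\label{C}
Let $F$ be a totally real cubic field. The following conditions on $\mu$ are equivalent.
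\begin{enumerate}
\item For some $U$ and $\Phi$, the $\mu$-component of $\cF_\Phi$ has a nonzero coefficient at a cubic form defining $F$.
\item $L(s,\mu)$ has a simple zero at $s=1/2$, and $L(1/2,\mu\otimes\rho_F)\neq0$.
\end{enumerate}
If $F/\Q$ is cyclic, these conditions hold for infinitely many $\mu$.
\end{BigThm}

In particular Theorem \ref{B} is nontrivial for every $\kk$. When $L(s,\mu)$ has a simple zero, $A_\mu(\kk)\otimes\Q$ is a line over the field of complex multiplication. Under any homomorphism $\Alb_U\to A_\mu$, the positions of the CM cycles on that line are therefore the coefficients of a cusp form on $G_2$.

Gross conjectured that the coefficients of suitable forms on $G_2$ are square roots of central values twisted by $\rho_F$. Baki\'c, Horawa, Li-Huerta and Sweeting \cite{BHLS1,BHLS2} proved this for CM forms, using the theta lift from the compact form of $\mathrm{PU}(3)$. Their construction requires $L(1/2,\mu)\ne0$. Ours is its arithmetic counterpart, and is nonzero only if $L(1/2,\mu)=0$.

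\subsection{Methods and earlier work}

Theorem \ref{A} is proved by embedding $X_V$ in a Shimura variety of type $\Uni(2n-1,1)$, where the CM cycle lies on a Shimura curve over $F$. There we can use the formula of Yuan--Zhang--Zhang \cite{YZZ}. The analogous seesaw for ordinary toric periods is used in \cite{BHLS1}, and Xue \cite{Xue} uses an arithmetic seesaw for diagonal cycles.

Theorem \ref{B} has two steps. We first view the CM points as pullbacks of special cycles from a locally symmetric space of $\SO(4,4)$, which has no complex structure, and obtain infinitely many elliptic modular forms with values in the Albanese variety. The use of Serre duality here is due to Borcherds \cite{Bor}. His products are replaced by a $3$-form, which is a regularized lift in the style of Bruinier--Funke \cite{BF} and Ehlen--Sankaran \cite{ES} with coefficients as in Funke--Millson \cite{FM}. The main work is to prove that its periods are rational, including those along chains that run into the boundary.

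In the second step these elliptic modular forms become the Fourier--Jacobi coefficients of a form on $G_2$. The method of proving automorphy from two generating subgroups was used by Kazhdan \cite{Kaz}, and by Pollack \cite{P2} in his converse theorem for the larger quaternionic groups. That exceptional theta lifts turn periods into Fourier coefficients goes back to Gross--Savin \cite{GrS}.

We do not prove a formula for the heights of the CM cycles, or modularity in the Chow group.

\subsection{Notation}

We write $\ee$ for the standard character of $\Q\backslash\A$, and $[G]$ for $G(\Q)\backslash G(\A)$. Spaces of Schwartz--Bruhat functions are denoted by $\cS$. All $L$-functions have center $1/2$. On the upper half plane $\tau=u+iv$ and $q=e^{2\pi i\tau}$. In estimates, $c$ and $C$ are positive constants that may change from line to line.

\section{The Albanese variety of a unitary Shimura variety}\label{s:albanese}

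The goal of this section is Theorem \ref{A}.

\subsection{Abelian integrals}

For a smooth complex variety $X$ with smooth compactification $X^*$, put $\HH(X)=H^1(X^*,\C)$. We view its elements as sums of a holomorphic and an antiholomorphic $1$-form. A rational class has a primitive $X\to\R/\Q$. By linearity, every $\omega\in\HH(X)$ has a primitive with values in
\[
\mathbb I=\C\otimes_\Q(\R/\Q),
\]
unique up to a locally constant function. Evaluating primitives on cycles of degree zero identifies $\Alb(X^*)(\C)\otimes\C$ with $\Hom_\C(\HH(X),\mathbb I)$. For a tower, $\HH$ denotes the direct limit.

\begin{Lem}\label{primitive}
Let $W$ be a Hermitian space of dimension $m\ge2$ for a CM extension $K/F$, of signature $(m-1,1)$ at one real place and positive definite at the others. There is a unique linear and $\Uni(W)(\A_f)$-equivariant choice of a primitive $\hat\omega$ for each $\omega\in\HH(X_W)$.
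\end{Lem}

\begin{proof}
Fix a level $U$ and a place $v$, split in $K$, at which $U$ is hyperspecial. Let $\mathsf T$ be the average over $U_vgU_v$, for some $g\in\SL_m(F_v)$ not in $U_v$. By strong approximation, $1-\mathsf T$ kills the locally constant functions.

The elements of $\HH(X_W)^U$ are square integrable. Hence one fixed by $\mathsf T$ is fixed by $g$, and so by $\SL_m(F_v)$. By strong approximation it lifts to an $\SU(m-1,1)$-invariant $1$-form on the ball, and so is zero. Thus $1-\mathsf T$ is invertible on $\HH(X_W)^U$, and we must take $\hat\omega=(1-\mathsf T)u$ for any primitive $u$ of $(1-\mathsf T)^{-1}\omega$. Operators at different places commute, so this is independent of $v$ and $U$, and is equivariant.
\end{proof}

The map $\alb$ sends a zero-cycle $Z$ to the linear map $\omega\mapsto\hat\omega(Z)$. Equivalently, $(1-\mathsf T)\alb(Z)$ is the class of $(1-\mathsf T)Z$. Hecke correspondences on $X_V$ are defined over $\kk$, so $\alb$ commutes with $\mathrm{Aut}(\C/\kk)$. With $F$, $T$ and $z$ as in the introduction, define
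\[
\cP_F(\omega)=\int_{T(\Q)\backslash T(\A_f)}\hat\omega([z,t])\,dt\in\mathbb I .
\]
The integral is a finite sum.

\subsection{Theta series}\label{ss:theta}

Fix $\mu$, and $\delta\in\kk^\times$ of trace zero. For a Hermitian space $W$ over $\kk$ the form $\mathrm{Tr}_{\kk/\Q}(\delta\langle\cdot,\cdot\rangle)$ is symplectic, and $\mu$ splits the metaplectic cover over $\Uni(W)(\A)$ \cite{Kud}. We obtain a Weil representation, realized on theta functions, whose finite part is denoted $\cW(W)=\cW_{\mu,\delta}(W)$. The same construction applies over $K=\kk F$, with $\mu_K$. We always take the sign of $\delta$ for which the Gaussian of a positive line is fixed by its unitary group. The following facts are standard.

\begin{itemize}
\item[(W1)] The construction is compatible with orthogonal sums, and with restriction of scalars from $K$ to $\kk$ \cite{Kud}.
\item[(W2)] Let $W$ be a hyperbolic plane over $K_v$, where $v$ is finite and nonsplit. In the model $\cS(K_v)$, the linear forms invariant under the standard unipotent subgroup are the multiples of evaluation at $0$. Composition with $\mathrm{diag}(c,\bar c^{-1})$ multiplies them by $\mu_K(c)|c|_{K_v}^{1/2}$. In particular there is no nonzero $\SU(W)$-invariant form.
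\item[(W3)] For each place $v$ of $F$ there is exactly one class of Hermitian lines over $K_v$ whose Weil representation has a nonzero invariant linear form. These classes come from a global line if and only if $\mu_K$ has root number $+1$ \cite[Proposition 3.4]{Rog}, \cite{HKS}.
\item[(W4)] If a theta function on the unitary group of a line over $K$ pairs nontrivially with an automorphic character $\chi$, then $L(1/2,\mu_K\tilde\chi^{-1})\ne0$, where $\tilde\chi(x)=\chi(x/\bar x)$ \cite{Rog,Yang}.
\end{itemize}

If $W$ is positive definite, $\phi\in\cW(W)$ and the Gaussian give a theta function $\theta_\phi$ on $\Uni(W)(\Q)\backslash\Uni(W)(\A_f)$. Suppose instead that $W$ is as in Lemma \ref{primitive}, and that $z$ is a negative line. The Hermite functions of degree one along $z^\perp$ transform under the stabilizer of $z$ like the cotangent space at $z$ or its conjugate. Their theta functions are the coefficients of a closed $1$-form $\omega_\phi$ on $X_W$, which is holomorphic or antiholomorphic \cite[Chapter VIII]{BW}.

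We use this only when $X_W$ is compact or has dimension at least two, and then $\omega_\phi\in\HH(X_W)$. Indeed, by Koecher's principle it has at worst logarithmic poles on the toroidal compactification. Its residues vanish because the boundary components are disjoint and have negative normal bundles.

\subsection{A product formula}

\begin{Prop}\label{product}
Let $W$ be positive definite. On $X_{V\oplus W}$ we have
\[
\hat\omega_{\phi\otimes\phi'}\big([z,(h,h')]\big)=\hat\omega_\phi([z,h])\,\theta_{\phi'}(h')
\]
for $z\in\cD$, $h\in\Uni(V)(\A_f)$ and $h'\in\Uni(W)(\A_f)$. Likewise, if a $\kk$-space is obtained by restriction of scalars from a plane over $K\ne\kk$ as in Lemma \ref{primitive}, then $\hat\omega_\phi$ restricts to $\hat\omega_\phi$ on the Shimura curve of that plane.
\end{Prop}

\begin{proof}
The corresponding identities of $1$-forms follow from (W1). So, for fixed $h'$, the difference of the two sides is a locally constant function on the smaller Shimura variety, and it depends equivariantly on $\phi$. Its value at a point is then a linear map on the Weil representation, invariant under the finite adelic points of the smaller special unitary group. At almost all inert places that group contains the special unitary group of a hyperbolic plane. The map is zero by (W1) and (W2).
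\end{proof}

\begin{Cor}\label{split vanishing}
Suppose $F=F_0\times F_1$ with $F_1$ a field, and that in the resulting decomposition $V=V_0\oplus V_1$ the space $V_1$ is definite. If $L(1/2,\mu_{\kk F_1})=0$ then $\cP_F(\omega_\phi)=0$ for all $\phi$.
\end{Cor}

\begin{proof}
Apply the proposition to the two embeddings of $V$ in $V_0\oplus V_1\oplus V_1$. This gives
\[
\hat\omega_{\phi_0\otimes\phi_1}([z,(t_0,t_1)])\,\theta_{\phi'}(1)=\hat\omega_{\phi_0\otimes\phi'}([z,(t_0,1)])\,\theta_{\phi_1}(t_1).
\]
Choose $\phi'$ with $\theta_{\phi'}(1)\neq0$, integrate over $t_1$, and use (W4).
\end{proof}

\subsection{Proof of Theorem \ref{A}}

The existence of an invariant linear form is clearly necessary, so assume it. Write $V$ as the line $K$ with form $\lambda x\bar y$, where $\lambda\in F^\times$ is negative at exactly one real place. At each real place the class singled out by (W3) is the positive one. Hence $\mu_K$ has root number $-1$, and $L(1/2,\mu_K)=0$.

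Let $V_1$ be the line $K$ with form $x\bar y$, and $T_1$ its unitary group. Choose $\phi_1$ and a character $\chi$ of $T_1(\Q)\backslash T_1(\A_f)$ with $\int\theta_{\phi_1}\bar\chi\ne0$. Let $W$ be the plane $V_1\oplus V$ over $K$. Using both parts of Proposition \ref{product} we find, on the Shimura curve $X_W$,
\begin{equation}\label{seesaw}
\iint\hat\omega_{\phi_1\otimes\phi}([z,(t_1,t)])\,\bar\chi(t_1)\,dt_1\,dt=\cP_F(\omega_\phi)\int\theta_{\phi_1}(t_1)\bar\chi(t_1)\,dt_1 .
\end{equation}
This identity holds for every $\phi_1$ and $\phi$.

Let $\sigma$ be the automorphic representation of $\Uni(W)$ on the theta functions with central character $\chi$, and $\Sigma\subset\HH(X_W)$ the corresponding space of $1$-forms. The local $\chi$-coinvariants of the Weil representation are irreducible. They are nonzero, and have a nonzero $T(\A_f)$-invariant form, by (W1) and our choices. The Rallis inner product formula involves only the value of a unitary Hecke $L$-function at $s=1$, so $\sigma\ne0$ \cite{GQT}. Thus $\Sigma\cong\sigma_f$, and (\ref{seesaw}) shows that $\cP_F$ is nonzero if and only if the $T$-period $\cP$ on $X_W$ is nonzero on $\Sigma$. The base change of $\sigma$ is $\mu_K\boxplus\tilde\chi\mu_K^{-1}$. By (W4), its $L$-function has the same order at $1/2$ as $L(s,\mu_K)$.

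We pass to a quaternion algebra. Identify $W$ with $B=K\oplus jK$, where $j^2=-\lambda$. The maps $x\mapsto bxs^{-1}$ identify $\mathrm{GU}(W)$ with $(B^\times\times K^\times)/F^\times$, and $T$ with the diagonal copy of $K^\times/F^\times$. Extend $\chi$ to a Hecke character $\nu$ of $K$ of finite order. There is an automorphic representation $\pi$ of $B^\times$, of parallel weight two, such that the functions in $\sigma$ are restrictions of functions in $\pi\boxtimes\nu^{-1}$ \cite{LL}. The base change of $\sigma$ has $L$-function $L(s,\pi_K\otimes\nu^{-1})$.

The representation $\pi\boxtimes\nu^{-1}$ contributes $\pi_f\otimes\C^2$ to the cohomology of the Shimura curve of $\mathrm{GU}(W)$. The two copies are the holomorphic and antiholomorphic forms. On this space $\cP$ is the pairing with the Heegner point of \cite{YZZ}; their normalization by the Hodge class is Hecke equivariant, and so agrees with ours. By \cite[Theorems 1.2 and 1.3]{YZZ}, the space of $T(\A_f)$-invariant forms on $\pi_f\boxtimes\nu^{-1}$ has dimension at most one, and when it is nonzero
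\begin{equation}\label{yzz}
\cP\ne0\text{ on }\pi_f\otimes\C^2\iff L'(1/2,\pi_K\otimes\nu^{-1})\ne0 .
\end{equation}

Locally, $\Uni(W)$ and the center generate a subgroup of index at most two in $\mathrm{GU}(W)$. So $\sigma_f$ is a direct summand of $\pi_f\boxtimes\nu^{-1}$, of multiplicity one. It carries an invariant form, and hence $\cP$ vanishes on the complement of $\sigma_f\otimes\C^2$.

It remains to see that the restriction of $\sigma_f\otimes\C^2$ to $X_W$ is exactly $\Sigma$. Since $\pi_K$ is not cuspidal, $\pi$ is isomorphic to its twist by $\eta_{K/F}\circ\mathrm{Nrd}$. By multiplicity one, multiplication by this character preserves the space of $\pi$. It acts on the two copies of $\sigma_f$ by opposite signs, because $\eta_{K/F}$ is odd at the real place where $B$ splits. The functions in the copy with sign $-1$ vanish on $\Uni(W)(\A)$. So the restriction is irreducible, and it contains $\Sigma$. Theorem \ref{A} now follows from (\ref{yzz}). \qed

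\section{CM cycles on Picard modular surfaces}

From now on $n=3$. As $n$ is odd, $\Uni(V)\to H$ is surjective on rational and on adelic points.

\subsection{The cycles}\label{ss:cycles}

By \cite{GR} and \cite[Theorem 1.1]{Liu}, the direct limit of the $\HH(S_U)$ is $\bigoplus_\mu\HH[\mu]$. Here $\HH[\mu]$ is spanned by the averages over the center of the $\omega_\phi$, as $\delta$ and $\phi$ vary. The factor of $\Alb_U$ belonging to the Galois orbit of $\mu$ is $\kk$-isogenous to a factor of a power of $A_\mu$. The \emph{$\mu$-component} of a point is its restriction to $\HH[\mu]$. By Kolyvagin--Logachev \cite{KL}, and because $A_\mu$ is isogenous to its twist by $\eta$,
\begin{equation}\label{kolyvagin}
L(1/2,\mu)\neq0\implies A_\mu(\kk)\text{ is finite}.
\end{equation}

Let $\pp$ be a monic rational cubic with distinct real roots, and let $\phi\in\cS(J(\A_f))^U$. Define
\[
\cX(\pp,\phi)=\sum_{(x,h)}\phi(h^{-1}x)\,[z(x),h],
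\]
the sum being over the $H(\Q)$-orbits of pairs in which $x$ has characteristic polynomial $\pp$. The sum is finite, because a closed orbit contains finitely many arithmetic orbits of lattice points. For a root $\vartheta$ of $\pp$, let $\cX_\vartheta(\pp,\phi)$ be the part where $x$ acts on $z(x)$ by $\vartheta$. Unfolding gives
\begin{equation}\label{unfold}
\mathrm{vol}(U)\,\hat\omega(\cX(\pp,\phi))=\sum_x\int_{H_x(\A_f)\backslash H(\A_f)}\phi(h^{-1}x)\,\cP_{\Q[x]}(h\omega)\,dh,
\end{equation}
where $x$ runs over the $H(\Q)$-orbits, and similarly for $\cX_\vartheta$.

\subsection{Rationality and heights}

\begin{Prop}\label{basic}
The cycles have the following properties.
\begin{enumerate}
\item An automorphism $\sigma$ of $\C$ over $\kk$ takes $\cX_\vartheta(\pp,\phi)$ to $\cX_{\sigma\vartheta}(\pp,\phi)$. In particular $\alb(\cX(\pp,\phi))$ lies in the finite dimensional space $\Alb_U(\kk)\otimes\C$.
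\item If $\pp$ is reducible then $\alb(\cX(\pp,\phi))=0$.
\item Fix $U$ and a lattice $L\subset J$. If $\phi$ is supported on $L\otimes\hat\Z$, and the roots of $\pp$ are bounded by $R\ge1$, then $\|\alb(\cX(\pp,\phi))\|\le CR^C\sup|\phi|$.
\end{enumerate}
\end{Prop}

\begin{proof}
Pull back to the Shimura variety of $\mathrm{GU}(V)$, which classifies polarized abelian threefolds $A$ with $\kk$-action and level structure. The multiplicity of the cycle at $A$ is the sum of the values of $\phi$, transported by the level structure, on the $\kk$-linear symmetric quasi-endomorphisms of $A$ with characteristic polynomial $\pp$. The root $\vartheta$ is the eigenvalue on the one dimensional $\kk$-eigenspace of $\mathrm{Lie}(A)$. This proves (1).

For (2) consider each $\mu$-component. If $L(1/2,\mu)\ne0$, use (1) and (\ref{kolyvagin}). If $L(1/2,\mu)=0$, then also $L(1/2,\mu_{\kk F_1})=0$ for every real field $F_1$ of degree at most two. Now use (\ref{unfold}) and Corollary \ref{split vanishing}.

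For (3) we may assume that $\pp$ is irreducible, and work on one connected component. Move $z(x)$ into one of finitely many Siegel sets, and let $e\in V$ span the isotropic line of its cusp. For the majorant of $V_\R$ at $z(x)$, the operator $x$ has norm at most $R$. The vectors $e,xe,x^2e$ are a basis of $V$ lying in a fixed lattice, so their determinant is bounded below. Hence $\|e\|\gg R^{-1}$. This bounds the position of $z(x)$ in the Siegel set, so the coordinates of $x$ are $O(R^C)$. The cycle therefore has $O(R^C)$ terms.

We measure norms by the N\'eron--Tate height. Let $\mathcal L$ be the Hodge bundle. For large $m$ the bundle $\mathcal L^m(-\partial S_U^*)$ is ample, so off the boundary the N\'eron--Tate height of $\alb(s)$ is bounded by a linear function of $h_{\mathcal L}(s)$. By \cite{Fal}, $h_{\mathcal L}(s)$ is bounded by a linear function of the Faltings height of $A$. Our $A$ has multiplication by an order of discriminant $O(R^C)$. It therefore has an isogeny of degree $O(R^C)$ to a threefold with multiplication by the maximal order and a primitive CM type. The Faltings height of the latter is at most a power of the discriminant \cite[Corollary 3.3]{Tsi}. So every point of the cycle has height $O(R^C)$.
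\end{proof}

\section{Elliptic modular forms}\label{s:elliptic}

Here we group the CM points by the trace of $x^2$, and show that the resulting $q$-series are modular.

\subsection{The statement}

Let $J_0\subset J$ be the trace zero subspace, with the form $Q(x)=\frac12(x,x)=\frac12\mathrm{tr}(x^2)$ of signature $(4,4)$. Let $J'$, $J_0'$ and $H'$ be the analogous objects for a positive definite Hermitian space of dimension three. Two Hermitian spaces of odd dimension over a $p$-adic field are similar, so we may fix an isomorphism of Jordan algebras $J(\A_f)\cong J'(\A_f)$.

Let $\mathcal H_\ell$ be the space of rational harmonic polynomials of degree $\ell$ on $J_0$, and fix an $H$-invariant $P\in\mathcal H_\ell$. Both $P(x)$ and $Q(x)$ depend only on the characteristic polynomial of $x$. So we may write $P(\pp)$ and $Q(\pp)$, and regard $P$ as a harmonic polynomial on $J_0'$. For $\phi\in\cS(J_0(\A_f))$ and small $U$, put
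\[
Y_m(\phi,\omega)=\mathrm{vol}(U)\sum_{Q(\pp)=m}P(\pp)\,\hat\omega(\cX(\pp,\phi)),
\]
where $\pp$ has trace zero. This is independent of $U$, and invariant under the diagonal action of $H(\A_f)$. We compose it with an arbitrary linear form on $\mathbb I$, and treat it as a complex number.

Consider a series $\sum_{m\ge0}c_mq^m$ whose coefficients are linear forms on $\cS(J_0(\A_f))$. Call it \emph{modular} if it converges for each $\phi$, and transforms under $\SL_2(\Z)$ like the theta series $\phi\mapsto\sum_{x\in J_0'}\phi(x)P(x)q^{Q(x)}$ of weight $4+\ell$.

\begin{Thm}\label{sl2}
For every $\omega$ the series $\sum_{m>0}Y_m(\cdot,\omega)q^m$ is modular.
\end{Thm}

A \emph{relation} is a weakly holomorphic form $g(\tau)=\sum_mg_mq^{-m}$ of weight $-2-\ell$ and of the dual type, with values in a finite dimensional subspace of $\cS(J_0(\A_f))$. Suppose a formal series has the correct behavior under $\tau\mapsto\tau+1$ and under $-1$. By \cite[Theorem 3.1]{Bor}, it is modular if and only if $\sum_mc_m(g_m)=0$ for every relation $g$. By \cite{McG}, the relations are spanned by those with rational coefficients. Put
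\[
\Delta(g,\omega)=\sum_mY_m(g_m,\omega).
\]

For $r\in\Q$, let $\mathcal C_r\subset J_0$ be the variety of elements with eigenvalues $r,r,-2r$. On it $Q=3r^2$. Call a relation \emph{regular} if $g_{3r^2}$ vanishes on $\mathcal C_r(\A_f)$ for every $r$. Sections \ref{ss:form} to \ref{ss:periods} prove the following.

\begin{Prop}\label{regular}
If $g$ is regular then $\Delta(g,\omega)=0$.
\end{Prop}

We start with a reduction. We may assume that $g$ is rational. Choose $U$ fixing $g$ and $\omega$, and a prime $p=\mathfrak p\bar{\mathfrak p}$ split in $\kk$ at which $U$ is hyperspecial. Let $\mathsf t=\mathsf T_1-\mathsf T_2$ be the difference of the two fundamental Hecke operators of $\mathrm{PGL}_3(\Q_p)$. Its eigenvalue at the Satake parameter $(c_1,c_2,c_3)$ is $\pm p\prod(1-c_i)$.

The parameter of $\HH[\mu]$ is $(\gamma p^{1/2},\gamma p^{-1/2},\gamma^{-2})$ with $\gamma=\mu(\mathfrak p)^{\pm1}$ \cite{GR}. Here $|\gamma|=1$. Also $\gamma^2\ne1$, since a power of $\gamma^2$ is $\varpi/\bar\varpi$ for a generator $\varpi$ of a power of $\mathfrak p$. So $\mathsf t$ is invertible on $\HH(S_U)$. As $\Delta(\mathsf tg,\omega)=-\Delta(g,\mathsf t\omega)$, we may replace $g$ by $\mathsf tg$, which is again regular.

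Let $\mathfrak b\subset J_0$ be the stabilizer of an isotropic line of $V$, and $\mathfrak n\subset\mathfrak b$ the subspace of nilpotent elements. For $x\in\mathfrak b$, the function $h\mapsto\int_{\mathfrak n(\A_f)}\phi(h^{-1}(x+x'))\,dx'$ transforms under the Borel subgroup by its modulus character. Its Satake parameter is therefore $(p,1,p^{-1})$, and it is killed by $\mathsf t$. So after the replacement
\begin{equation}\label{no constant}
\int_{\mathfrak n(\A_f)}g_m(h^{-1}(x+x'))\,dx'=0
\end{equation}
for all $m$, $h$, $\mathfrak b$ and $x\in\mathfrak b$.

We can now work on one component $S=\Gamma\backslash\cD$. After translating $g$ we may assume that it is the identity component. Put $c(x)=g_{Q(x)}(x)$. It suffices to prove that
\begin{equation}\label{goal}
\sum_{x\bmod\Gamma}c(x)P(x)\,[z(x)]
\end{equation}
has degree zero and is torsion in the Albanese variety of $S^*$. For this we may shrink $\Gamma$. So assume that $\Gamma$ lies in a neat congruence subgroup $\Gamma'\subset\SO(J_0)(\Q)$ which fixes $g$ and is contained in the identity component of $\SO(4,4)$.

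\subsection{A singular three-form}\label{ss:form}

Let $\mathbb D$ be the space of negative $4$-planes in $J_0(\R)$, and $\mathcal N$ its tautological bundle. At a point of $\mathbb D$ write $x=x^++x^-$ and $\|x\|^2=|x^+|^2+|x^-|^2$. The section $s_x=x^-$ of $\mathcal N$ vanishes on a submanifold $\mathbb D(x)$, transversally if $x\ne0$.

There is an embedding $\cD\to\mathbb D$ for which the positive space at $z$ consists of the $x$ preserving $z$. The restriction of $\mathcal N$ is the holomorphic tangent bundle, and we orient $\mathcal N$ accordingly. The restriction of $s_x$ is the holomorphic vector field defined by $x$. If $x$ has distinct eigenvalues, this field has a single simple zero $z(x)$ when they are all real, and no zero otherwise.

Let $\mathbf U$ be the Mathai--Quillen Thom form of $\mathcal N$ \cite{MQ}, with Gaussian factor $e^{-2\pi|\cdot|^2}$. For $e\in J_0(\C)$ define
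\[
\varphi(x)=s_x^*\mathbf U,\qquad \kappa_e(x)=s_x^*(\iota_{s_e}\mathbf U),\qquad\psi(x)=\kappa_x(x).
\]
Let $\partial_e$, $\mathcal E$ and $\square$ be the directional derivative, the Euler operator and the Laplacian in the variable $x$. We use four properties of these forms.

\begin{itemize}
\item[(a)] $d\varphi=0$ and $\partial_e\varphi=d\kappa_e$, by Cartan's formula. Hence $\mathcal E\varphi=d\psi$.
\item[(b)] At each point, $\varphi$ and $\kappa_e$ are $e^{-2\pi|x^-|^2}$ times polynomials in $x^+$ of degrees at most $4$ and $3$, because $\nabla s_x$ is linear in $x^+$. Also $\kappa_e$ depends only on $e^-$.
\item[(c)] $\varphi$ is the Kudla--Millson form \cite{KM,Bra}, so $(\mathcal E-\square/4\pi)\varphi=0$.
\item[(d)] On $\cD$ we have $\psi=d^c\psi'$ for an $H(\R)$-equivariant $2$-form $\psi'$ of the shape in (b). This is the double transgression formula for the Thom form of a holomorphic Hermitian bundle \cite[Section 3]{BGS}.
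\end{itemize}

The operators $D_e=(e,x)-\partial_e/4\pi$ commute with each other, and raise the eigenvalues of $\mathcal E-\square/4\pi$ by one. For a polynomial $R$, define $R(D)$ by substituting $D_e$ for $(e,\cdot)$. For $R\in\mathcal H_\ell$ and dual bases $e_i$, $e^i$, put
\[
\varphi_R=R(D)\varphi,\qquad\psi_R=R(D)\psi+\frac1{2\pi}\sum_i(\partial_{e_i}R)(D)\,\kappa_{e^i}.
\]
Then $(\mathcal E-\ell)\varphi_R=d\psi_R$. It suffices to check this for $R=(e,\cdot)^\ell$ with $e$ isotropic, where it follows from (a) and $[\mathcal E,D_e]=D_e+\partial_e/2\pi$. Thus the forms
\[
\varphi_R(x,v)=v^{-\ell/2}\varphi_R(\sqrt v\,x),\qquad\psi_R(x,v)=\tfrac12v^{-1-\ell/2}\psi_R(\sqrt v\,x)
\]
satisfy $\partial_v\varphi_R(x,v)=d\psi_R(x,v)$. By (b), for $v\ge1$
\begin{equation}\label{bound}
|\psi_R(x,v)|\ll\|R\|\,v^{1/2}(1+\|x\|)^{\ell+3}e^{-\pi v|x^-|^2}.
\end{equation}
By (b) again, $D_e$ kills $\varphi$ and every $\kappa_{e'}$ at a point where $e=e^-$. Hence $\varphi_R(x,v)$ differs from $R(x^+)\varphi(\sqrt v\,x)$ by $O(ve^{-2\pi v|x^-|^2})$. So it tends to the current $R(x)\delta_{\mathbb D(x)}$ as $v\to\infty$. The same holds on $\cD$ if $x$ has distinct eigenvalues.

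\begin{Lem}\label{dc}
On $\cD$ we have $\psi_P=d^c(P(D)\psi')$.
\end{Lem}

\begin{proof}
By (d) it suffices to show that the second term of $\psi_P$ vanishes at each $z\in\cD$. Take a basis adapted to $z$. Only the $e_i$ in the negative space contribute. The involution $x^++x^-\mapsto x^+-x^-$ lies in $H(\R)$, so $P$ is even in $x^-$ and these $\partial_{e_i}P$ are odd in $x^-$. Every monomial of $(\partial_{e_i}P)(D)$ thus contains a $D_e$ with $e=e^-$, and kills $\kappa_{e^i}$.
\end{proof}

Let $\mathfrak F(v_0)$ be the standard fundamental domain for $\SL_2(\Z)$, truncated at height $v_0\ge1$. Define
\[
\Psi_R(\tau)=\sum_{x\in J_0}g(\tau)(x)\,\psi_R(x,v)\,q^{Q(x)},\qquad\xi_{R,v_0}=\int_{\mathfrak F(v_0)}\Psi_R(\tau)\,du\,dv .
\]
The same series formed with $\varphi_R$ has weight two in $\tau$, by (c) and \cite{Vig}, and its $\bar\tau$-derivative is $\frac i2d\Psi_R$. Stokes' theorem on $\mathfrak F(v_0)$ gives the first of the identities
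\begin{equation}\label{stokes}
d\xi_{R,v_0}=\sum_xc(x)\varphi_R(x,v_0),\qquad\xi_{R,v_0}=\xi_{R,1}+\sum_xc(x)\int_1^{v_0}\psi_R(x,v)\,dv,
\end{equation}
and integration in $u$ gives the second.

The function $c$ is supported on a lattice, where $Q$ is bounded above on its support. It vanishes at $0$ and is $O(e^{C\|x\|})$. Let $Z$ be the locally finite union of the $\mathbb D(x)$ with $c(x)\ne0$. By (\ref{bound}), the term indexed by $x$ is dominated near $\mathbb D(x)$ by the integrable function $|x^-|^{-3}$. Hence $\xi_{R,v_0}$ converges as $v_0\to\infty$, smoothly off $Z$ and locally in $L^1$, to a form $\xi_R$ with
\begin{equation}\label{current}
d\xi_R=\sum_xc(x)R(x)\,\delta_{\mathbb D(x)} .
\end{equation}
The same is true on $\cD$, because $g$ is regular. Together the $\xi_R$ make up a form on $\Gamma'\backslash\mathbb D$ with coefficients in the dual of $\mathcal H_\ell$. We write $\xi$ for the restriction of $\xi_P$ to $S$. Thus $d\xi$ is the cycle (\ref{goal}).

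\subsection{Behavior near the boundary}

Fix a cusp of $S$. Choose a basis of $V$ with antidiagonal Gram matrix whose first vector spans the isotropic line. Put $\mathsf a(y)=\mathrm{diag}(y,1,y^{-1})$, and let $z_0\in\cD$ be a point whose Cartan involution inverts $\mathsf a(y)$. The weights of $\mathsf a$ on $J_0$ are $2,1,1,0,0,-1,-1,-2$. The subspaces $\mathfrak n$ and $\mathfrak b=\mathfrak n^\perp$ are spanned by the positive and the nonnegative weight spaces.

Choose a complete flag in $\mathfrak n$ beginning with the line of weight two. Its stabilizer is a Borel subgroup of $\SO(J_0)$. The unipotent radical $N'$ of that subgroup acts trivially on $\mathfrak b/\mathfrak n$, and contains the unipotent radical $N_H\subset H$ of the cusp. A neighborhood of the cusp in $S$ consists of the points $n\,\mathsf a(y)z_0$ with $n\in(\Gamma\cap N_H)\backslash N_H(\R)$ and $y$ large.

\begin{Lem}\label{decay}
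Let $n$ vary in a compact subset of $N'(\R)$. For large $y$ the point $n\,\mathsf a(y)z_0$ is not in $Z$. At this point the forms $\xi_{R,v_0}$ and their derivatives are $O(e^{-c\sqrt y})$, uniformly in $v_0$.
\end{Lem}

\begin{proof}
All norms are taken at the point in question. We claim that $|x^-|\gg1$ whenever $c(x)\ne0$. If $x\notin\mathfrak b$ then $\|x\|\gg y$, and $|x^-|^2=\frac12\|x\|^2-Q(x)$ is large. If $x\in\mathfrak b$, its diagonal is $(\lambda,-\lambda-\bar\lambda,\bar\lambda)$ with $\lambda$ in a fixed lattice of $\kk$, and $|x^-|\gg|\mathrm{Im}\,\lambda|$. As $g$ is regular, $\lambda\ne\bar\lambda$. This proves the claim. With (\ref{bound}) and (\ref{stokes}), it shows that the region $v\ge\sqrt y$ contributes $O(y^Ce^{-c\sqrt y})$.

Now let $v\le\sqrt y$. Each term of $\Psi_R(\tau)$ is $g(\tau)(x)$ times a polynomial times $e^{2\pi iuQ(x)}e^{-\pi v\|x\|^2}$, and $g(\tau)=O(e^{Cv})$. The terms with $x\notin\mathfrak b$ contribute $O(e^{-cy^2})$. On each coset of $\mathfrak n$ in $\mathfrak b$ the form $Q$ is constant, and the Gaussian has width $\gg y/\sqrt v$ in every direction. Apply Poisson summation on these cosets. The zero frequency vanishes by (\ref{no constant}), and the others contribute $O(y^Ce^{Cv-cy^2/v})$ in total.
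\end{proof}

The second half of the proof applies equally to the theta series of $P(D)\psi'$. So by Lemma \ref{dc}, the restriction of $\xi_{P,v_0}$ to $S$ is $d^c$ of a rapidly decreasing form. Every $\omega\in\HH(S)$ has moderate growth and is killed by $d^c$. Integrating by parts and letting $v_0\to\infty$, we get
\begin{equation}\label{orthogonal}
\int_S\omega\wedge\xi=0 .
\end{equation}

Near each cusp $\xi$ is closed, and integration from $y$ to $\infty$ gives a rapidly decreasing primitive $\xi'$. Put $\xi_c=\xi-d(\epsilon\xi')$, where $\epsilon$ is a cutoff function supported near the cusps and equal to $1$ for large $y$. Then $\xi_c$ vanishes near the boundary of $S^*$. It has the same differential as $\xi$, and it still satisfies (\ref{orthogonal}).

\subsection{Rationality of periods}\label{ss:periods}

\begin{Lem}\label{rational}
The integral of $\xi_c$ over any integral $3$-cycle in $S^*$ that avoids $Z$ is rational.
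\end{Lem}

\begin{proof}
We first work in $\Gamma'\backslash\mathbb D$. A theorem of Li and Sun \cite[Theorem 1.8]{LS} computes the cohomology of a congruence subgroup in degrees below the least degree in which an infinite dimensional irreducible unitary representation has cohomology. That degree is at least the real rank \cite[Chapter V]{BW}, which is four. Their theorem gives
\[
H^3(\Gamma',\mathcal H_\ell\otimes\C)=\mathcal H_\ell^{\Gamma'}\otimes H^3_{\mathrm{ct}}(\SO(4,4),\C)=0 .
\]
The last group vanishes because the Cartan involution is inner. So a $3$-cycle with coefficients in $\mathcal H_\ell$ bounds a rational chain. If the cycle avoids $Z$, then by (\ref{current}) the integral of $(\xi_R)$ over it is an intersection number of rational chains. It is therefore rational.

Next we claim that, at each cusp, the map
\begin{equation}\label{cap}
H_2(\Gamma\cap N_H,\Q)\to H_2(\Gamma'\cap N',\mathcal H_\ell),\qquad b\mapsto b\otimes P,
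\end{equation}
is zero. By the theorem of van Est it is the corresponding map on Lie algebra homology, which commutes with $\mathsf a$. The source has weight $3$, as $N_H$ is a Heisenberg group.

By Kostant's theorem the weights of the target are $(\rho-w\rho)-\ell w\epsilon_1$, where $w$ has length two in the Weyl group of $D_4$ and $\epsilon_1,\ldots,\epsilon_4$ are the usual coordinates. In these coordinates $\mathsf a=(2,1,1,0)$. It takes the value $1$ on the three outer simple roots and $0$ on the central one. So $\rho-w\rho$ is a sum of two roots of value at most one, while $w\epsilon_1\in\{\epsilon_1,\epsilon_2,\epsilon_3\}$ has positive value. The target has weights at most $2$, and the claim follows.

Now cut the given cycle at a height $y_1$ beyond the support of $\xi_c$. This leaves a chain whose boundary at each cusp is a $2$-cycle $b$ in the nilmanifold of $N_H$. By (\ref{cap}), $b\otimes P$ bounds a chain $b'$ in the nilmanifold of $N'$. Tensor our chain with $P$, attach the cylinders $b\times[y_1,y]$, and close them with the images of the $b'$ under $n\mapsto n\,\mathsf a(y)z_0$. For large $y$ we get a cycle avoiding $Z$. Its period is rational, and is independent of $y$ by homotopy. By Lemma \ref{decay} the contribution of the $b'$ tends to zero. So this period is the integral of $\xi_c$ over the given cycle.
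\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
Write (\ref{goal}) as $\sum n_z[z]$. It equals $d\xi_c$, so it has degree zero. Let $\omega\in H^1(S^*,\Z)$, with primitive $\mathsf u:S^*\to\R/\Z$. For almost all $t$ the level set $\mathsf u=t$ is a $3$-cycle avoiding $Z$, and
\[
I(t)=\int_{\mathsf u=t}\xi_c
\]
is rational by Lemma \ref{rational}. By Stokes' theorem $I$ is a step function, with a jump of $n_z$ at each $\mathsf u(z)$. By (\ref{orthogonal}),
\[
0=\int_{S^*}\omega\wedge\xi_c=\int_0^1I(t)\,dt\equiv-\sum n_z\mathsf u(z)\pmod\Q .
\]
So the cycle is torsion in the Albanese variety.
\end{proof}

\subsection{The degenerate terms}

\begin{proof}[Proof of Theorem \ref{sl2}]
By Proposition \ref{regular}, $\Delta(g,\omega)$ depends only on the restrictions of the $g_{3r^2}$ to the $\mathcal C_r(\A_f)$. So there are linear forms $\Delta_r(\cdot,\omega)$ on $\cS(\mathcal C_r(\A_f))$ such that
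\[
\Delta(g,\omega)+\sum_r\Delta_r(g_{3r^2},\omega)=0
\]
for every relation $g$. We may take their sum to have parity $(-1)^\ell$ under $x\mapsto-x$. Then
\[
\sum_{m>0}Y_m(\cdot,\omega)q^m+\sum_r\Delta_r(\cdot,\omega)q^{3r^2}
\]
is modular, and we must show that $\Delta_r=0$.

A nonzero modular form of integral weight at least two cannot have all its exponents in one square class \cite[Th\'eor\`eme 17]{Ser}. So the $\Delta_r$ are unique. It follows that they are bilinear and $H(\A_f)$-invariant. Put $\phi_\lambda(x)=\phi(\lambda^{-1}x)$ for $\lambda\in\Q^\times$. As $Y_{\lambda^2m}(\phi_\lambda,\omega)=\lambda^\ell Y_m(\phi,\omega)$, uniqueness also gives
\begin{equation}\label{homogeneous}
\Delta_0(\phi_\lambda,\omega)=\lambda^\ell\Delta_0(\phi,\omega).
\end{equation}

By the product formula there is a prime $p$ with $\eta_p(-1)=-1$. It is nonsplit in $\kk$. Restrict to the forms $\omega$ coming from one Weil representation, and fix all data away from $p$. Then $\Delta_r$ is an invariant pairing between $\cS(\mathcal C_r(\Q_p))$ and the local Weil representation. The group $\Uni(V)(\Q_p)$ has finitely many orbits on $\mathcal C_r(\Q_p)$, with unimodular stabilizers. By Frobenius reciprocity, the orbit of $x$ supports such a pairing only if the Weil representation has a nonzero linear form invariant under the stabilizer of $x$.

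Suppose $x$ is not regular nilpotent. Then there is a nondegenerate plane $W\subset V_p$ of one of two kinds.
\begin{itemize}
\item $W$ is hyperbolic, and the stabilizer contains $-1_W$ and a maximal unipotent subgroup of $\Uni(W)$. There is no invariant form by (W2), since $\mu_p(-1)=-1$.
\item $W$ is anisotropic, and the stabilizer contains $\Uni(W)$. There is no invariant form by (W3), since $W$ contains lines of both classes.
\end{itemize}
So $\Delta_r=0$ for $r\ne0$, and $\Delta_0$ is determined by its restriction to the regular nilpotent elements.

There it is the integral of $\phi$ against an equivariant family of linear forms $l_x$. The invariant measure on an orbit of dimension six is homogeneous of degree three. Further, $\lambda x$ is the conjugate of $x$ by an element $\mathrm{diag}(\lambda,1,\lambda^{-1})$, and the stabilizer of $x$ contains the unipotent subgroup of the corresponding hyperbolic plane. So (W2) gives $l_{\lambda x}=\eta_p(\lambda)|\lambda|_p^{-1}l_x$. Scaling $\phi_p$ by $\lambda$ therefore multiplies $\Delta_0$ by $\eta_p(\lambda)|\lambda|_p^2$. Take $\lambda=p^j$, with $j>0$ even and so divisible that $\lambda$ fixes $\phi$ away from $p$. By (\ref{homogeneous}), $(p^{j\ell}-p^{-2j})\Delta_0=0$. Hence $\Delta_0=0$.
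\end{proof}

\subsection{An invariant distribution}

For each $\pp$ choose $x_\pp\in J'(\R)$ with characteristic polynomial $\pp$. For $\phi\in\cS(J_0'(\A))$ invariant under $H'(\R)\times U$, define
\[
\Lambda(\phi)=\sum_\pp\alb\big(\cX(\pp,\phi(x_\pp,\cdot))\big)\in\Alb_U(\kk)\otimes\C,
\]
the sum being over the $\pp$ of trace zero. By Proposition \ref{basic}(3) the sum converges absolutely, and is continuous in the archimedean component of $\phi$.

\begin{Cor}\label{invariant}
For every $\lambda\in\Q^\times$, the distribution $\Lambda$ is invariant under $\SL_2(\Q)$ acting through the Weil representation of $(J_0',\lambda Q)$.
\end{Cor}

\begin{proof}
Changing $\lambda$ conjugates the action by an element of $\mathrm{GL}_2(\Q)$, so take $\lambda=1$. Invariance under the rational upper unipotent matrices is clear, because $Q(\pp)$ is rational. It remains to treat $\SL_2(\Z)$.

Theorem \ref{sl2} gives this invariance when $\phi_\infty$ is an $\SL_2(\R)$-translate of $Pe^{-2\pi Q}$. The closed span of these translates contains every $Q^jPe^{-2\pi Q}$. Every invariant polynomial is a linear combination of the $Q^jP$, as $P$ and $j$ vary. By the density of the Hermite functions, the closed span is all of $\cS(J'_0(\R))^{H'(\R)}$.
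\end{proof}

\section{Modular forms on $G_2$}

We now assemble the series of Section \ref{s:elliptic} into a single automorphic form, and prove Theorems \ref{B} and \ref{C}.

\subsection{The minimal representation}\label{ss:minimal}

We follow \cite[Section 2]{BHLS1} and \cite{P1}. Let $G$ be the split group of type $G_2$, with short simple root $\alpha$ and long simple root $\beta$. The Jordan algebra $J'$ defines a quasi-split adjoint group $\tilde G$ of type $E_6$ containing $G\times H'$. Each root $\gamma$ of $G$ gives a subgroup $\tilde U_\gamma\subset\tilde G$, isomorphic to $\mathbb G_a$ if $\gamma$ is long and to $J'$ if $\gamma$ is short.

The Heisenberg parabolic $\tilde M\tilde N$ of $\tilde G$ meets $G$ in a parabolic $MN$ with $M\cong\mathrm{GL}_2$. The group $\tilde N$ has roots $\beta,\alpha+\beta,2\alpha+\beta,3\alpha+\beta,3\alpha+2\beta$. From here on $Z$ denotes its center $\tilde U_{3\alpha+2\beta}$. The characters $\ee_w$ of $[\tilde N]$ are indexed by
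\[
w=(a,b,c,d)\in\Q\oplus J'\oplus J'\oplus\Q,
\]
with coordinates dual to $3\alpha+\beta,\ldots,\beta$ in that order. The restriction of $\ee_w$ to $N$ depends only on the cubic form $f_w$ with coefficients $(a,\mathrm{tr}\,b,\mathrm{tr}\,c,d)$.

Let $\Omega$ be the $\tilde M$-orbit of $w_0=(1,0,0,0)$. Its points with $a\neq0$ are the $w(a,x)=n(x)w(a,0)$, where $n:J'\to\tilde U_\alpha$ is the natural isomorphism.

Let $\Pi=\Pi_\infty\otimes\Pi_f$ be the automorphic minimal representation of $\tilde G$. The minimal $K$-type of $\Pi_\infty$ is the three dimensional representation of the long root $\SU(2)$. So each $\Phi\in\Pi_f$ defines a modular form $\Theta$ of weight one on $\tilde G$, right invariant under $H'(\R)$ \cite[Section 1.1]{P1}. Let $\Theta_w$ be its $\ee_w$-coefficient. We use the following facts.

\begin{itemize}
\item[(M1)] $\Theta_w=0$ unless $w=0$ or $w\in\Omega(\Q)$. Each $\Pi_p$ has a unique $\ee_{w_0}$-equivariant linear form up to scalars. The function $\Theta_{w_0}$ is left invariant under $H'(\A)$. See \cite{GS} and \cite[Sections 2.7 and 2.8]{BHLS1}.
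\item[(M2)] On $\tilde G(\R)$, the function $\Theta_w$ is a multiple of the explicit Whittaker function $W_w$ of \cite[Theorem 1.2.1]{P1}. The formula given there shows that $W_w$ restricts on $G(\R)$ to the weight one Whittaker function $W_{f_w}$ of $G$.
\end{itemize}

The elements of $J$ are not rational points of $J'$, so we need coefficients indexed by adelic points. Let $M^1\cong\SU(3,3)$ be the simply connected cover of the derived group of $\tilde M$. The stabilizer of $w_0$ in $M^1$ is $\mathrm{Res}_{\kk/\Q}\SL_3\ltimes J'$. Its Galois cohomology is trivial, so $M^1$ is transitive on the rational and the adelic points of $\Omega$. Its $\Q_p$-points form a perfect group, and so fix the local linear form in (M1). By strong approximation, $\Theta_{w_0}$ is left invariant under all its adelic points.

We may therefore define $\Theta_{mw_0}(g)=\Theta_{w_0}(m^{-1}g)$ for $m\in M^1(\A)$. This agrees with the old definition on $\Omega(\Q)$. As $\tilde M$ normalizes $M^1$, we have
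\begin{equation}\label{equivariance}
\Theta_w(ng)=\ee_w(n)\Theta_w(g),\qquad\Theta_{mw}(mg)=\Theta_w(g)
\end{equation}
for $w\in\Omega(\A)$, $n\in\tilde N(\A)$, and $m$ in $M^1(\A)$, $\tilde M(\Q)$ or $H'(\A)$. The values of $\Phi$ used in (\ref{cycle}) are defined by
\[
\Theta_w(g_\infty)=\Phi(w_f)\,W_{w_\infty}(g_\infty).
\]

\subsection{The series}

Fix $\Phi\in\Pi_f^U$. For $f$ irreducible with real roots, and $g\in G(\A)$, put
\[
\cF_f(g)=\alb\big(\cX(f,g_f\Phi)\big)\,W_f(g_\infty).
\]
Let $a$ be the leading coefficient of $f$, and $\pp$ the characteristic polynomial of the $x$ occurring in (\ref{cycle}). By (M2),
\begin{equation}\label{coefficient}
\cF_f(g)=\alb\Big(\cX\big(\pp,\ x\mapsto\Theta_{w(a,(x_\pp,x))}(g)\big)\Big).
\end{equation}

An element $\gamma\in M(\Q)$ takes $w(a,x)$ to $w(a',x')$, where $x'$ is a fractional linear transform of $x$ and $a'$ depends only on $f$. One checks this on the usual generators of $\mathrm{GL}_2$. As $z(x')=z(x)$, it follows from (\ref{equivariance}) that $\cF_{\gamma f}(\gamma g)=\cF_f(g)$. Also $\cF_f$ transforms under $N(\A)$ by the character attached to $f$. So
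\[
\cF_Z=\sum_f\cF_f
\]
is left invariant under $M(\Q)N(\Q)$. Let $\SL_2^\alpha$ and $\SL_2^\beta$ be the simple root subgroups of $G$. The upper Borel subgroup $B^\beta\subset\SL_2^\beta$ lies in $MN$, and we define
\begin{equation}\label{series}
\cF_\Phi(g)=\sum_{\gamma\in B^\beta(\Q)\backslash\SL_2^\beta(\Q)}\cF_Z(\gamma g).
\end{equation}

Let $s\in\SL_2^\beta(\Q)$ be the Weyl element. By the Bruhat decomposition,
\begin{equation}\label{bruhat}
\cF_\Phi=\cF_Z+\sum_{a\in\Q^\times}\mathcal G_a,\qquad\mathcal G_a(g)=\sum_{r\in\Q}\sum_f\cF_f(su_\beta(r)g),
\end{equation}
where the last sum is over the $f$ with leading coefficient $a$. Convergence is proved below.

\subsection{Proof of Theorem \ref{B}}

Let $Y\subset\tilde N$ be the maximal abelian subgroup with roots $2\alpha+\beta$, $3\alpha+\beta$, $3\alpha+2\beta$. A point $(a,0,c,d)$ of $\Omega$ with $a\ne0$ has $c=d=0$. So by (M1), $\Theta_{w(a,0)}$ is also the Fourier coefficient of $\Theta$ along $Y$ for the restriction of $\ee_{w(a,0)}$.

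The element $s$ normalizes $Y$, exchanges its two long roots, and exchanges $\alpha$ with $\alpha+\beta$. Put $u(x,r)=s^{-1}n(-x)s\,u_\beta(r)\in\tilde N$. We obtain
\begin{equation}\label{schroedinger}
\phi_{a,g}(x,r):=\Theta_{w(a,x)}(su_\beta(r)g)=\int_{[Y]}\Theta\big(y\,u(x,r)g\big)\,\ee(-ay_Z)\,dy
\end{equation}
for $(x,r)\in J'(\A)\times\A$, where $y_Z$ is the coordinate of $y$ along $Z$, with a suitable sign.

The $u(x,r)$ form a Lagrangian complement to $Y/Z$. Hence (\ref{schroedinger}) says that $\phi_{a,g}$ is the vector in the Schr\"odinger model whose theta function is the $a$-th Fourier coefficient, along $Z$, of the smooth function $n\mapsto\Theta(ng)$ on $[\tilde N]$. In particular $\phi_{a,g}$ is a Schwartz--Bruhat function. It is invariant under $H'(\R)\times U$ by (\ref{equivariance}). Since $\Theta$ is automorphic,
\begin{equation}\label{jacobi}
\phi_{a,\gamma g}=\gamma\cdot\phi_{a,g}\qquad\text{for }\gamma\in\SL_2^\alpha(\Q),
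\end{equation}
where $\gamma$ acts through the Weil representation of the symplectic group of $\tilde N/Z$.

\emph{Convergence.} Fix $g_f$. A compact open subgroup of $Y(\A_f)$ fixes $\Theta(\cdot\,g)$. So on the support of $\phi_{a,g}$, the finite parts of $a$, $ax$ and $ar$ lie in fixed lattices. Differentiating (\ref{schroedinger}) in the directions of $Y(\R)$ multiplies it by $a$ and by the coordinates of $ax_\infty$ and $ar_\infty$. As $[\tilde N]$ is compact and $\Theta$ has uniform moderate growth, for every $j$
\[
|\phi_{a,g}(x,r)|\ll_j\big(1+|a|+\|ax_\infty\|+|ar_\infty|\big)^{-j}\,\|g_\infty\|^{C_j}.
\]
Apply Proposition \ref{basic}(3) in the variable $ax$. For one large $j$, it shows that the sum of the $\mathcal G_a$ converges absolutely and has moderate growth. The same holds for all right derivatives. It also holds for $\cF_Z$, which consists of the terms with $r=0$ at the point $s^{-1}g$.

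\emph{Automorphy.} Adding a scalar to $x$ does not change $z(x)$, and reducible polynomials contribute nothing by Proposition \ref{basic}(2). So (\ref{coefficient}) and (\ref{bruhat}) give
\begin{equation}\label{factor}
\mathcal G_a(g)=\sum_{r,r'\in\Q}\Lambda\big(x\mapsto\phi_{a,g}(x+r',r)\big).
\end{equation}
As a symplectic representation of $\SL_2^\alpha\times H'$, the space $\tilde N/Z$ is the orthogonal sum of $N/Z$ and $\Q^2\otimes J'_0$. The form on the second summand comes from a rational multiple of $Q$. Our polarization respects this decomposition. So the Weil representation in (\ref{jacobi}) is a tensor product of representations on $\cS(\A^2)$ and $\cS(J_0'(\A))$.

The distribution in (\ref{factor}) is the product of the theta distribution on the first factor and $\Lambda$ on the second. The first is invariant under $\SL_2^\alpha(\Q)$ by Poisson summation, and the second by Corollary \ref{invariant}. Hence each $\mathcal G_a$ is left invariant under $\SL_2^\alpha(\Q)$, and so is $\cF_\Phi$. By (\ref{series}) it is also invariant under $\SL_2^\beta(\Q)$. These two groups generate $G(\Q)$.

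\emph{The Fourier expansion.} Every term of (\ref{series}) is a linear combination of integrals of left translates of $\Theta$. So $\cF_\Phi$ has the correct $K$-type, and is killed by the Schmid operator of $G$, as each $W_f$ is. The center of the enveloping algebra of $G$ preserves the minimal $K$-type of $\Pi_\infty$, which is a whole isotypic component for the long root $\SU(2)$. It therefore acts on $\cF_\Phi$ by scalars. So $\cF_\Phi$ is a modular form of weight one.

The function $\mathcal G_a$ transforms under $Z(\A)$ by a nontrivial character. So the constant term of $\cF_\Phi$ along $Z$ is $\cF_Z$, and the Fourier coefficients are as claimed. Every $f$ that occurs has $a\neq0$, so the constant term along $\tilde U_{3\alpha+\beta}Z$ is zero. This group lies in the unipotent radicals of both standard maximal parabolics of $G$. Hence $\cF_\Phi$ is cuspidal. \qed

\subsection{Proof of Theorem \ref{C}}

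\begin{Lem}\label{onto}
Every $\phi\in\cS(J(\A_f))^U$ has the form $x\mapsto\Phi(w(1,x))$ with $\Phi\in\Pi_f^U$.
\end{Lem}

\begin{proof}
As $\Phi$ varies in $\Pi_f$, these functions form a subspace of $\cS(J(\A_f))$. The actions of $\tilde U_\alpha$ and $\tilde U_{2\alpha+\beta}$ show that it is stable under translations and under multiplication by characters. So it is zero or everything. If it were zero, then by (\ref{schroedinger}) every $\Theta$ would be left invariant under $Z(\A)$ and its rational conjugates, and hence constant on $\tilde G(\R)$. This is false. Finally, average over $U$.
\end{proof}

We have $L(s,\mu_K)=L(s,\mu)L(s,\mu\otimes\rho_F)$, and both factors are entire because $\rho_F$ is monomial or a sum of characters.

Assume condition (1). Then $A_\mu(\kk)$ is infinite, so $L(1/2,\mu)=0$ by (\ref{kolyvagin}). By (\ref{unfold}) and Theorem \ref{A}, the function $L(s,\mu_K)$ has a simple zero. This gives (2).

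Conversely assume (2), so that $L(s,\mu_K)$ has a simple zero and root number $-1$. Fix $\delta$. By (W3) there is a Hermitian line over $K$, negative at exactly one real place, whose Weil representation has an invariant form at every finite place. As a $\kk$-space it is isometric to $V$ with its form scaled by a positive rational number. Absorb this number into $\delta$. Theorem \ref{A} then gives an embedding $F\subset J$ and a form $\omega\in\HH[\mu]$ with $\cP_F(\omega)\ne0$.

Let $x$ generate $F$, let $\pp$ be its characteristic polynomial, and let $\vartheta$ be its eigenvalue on $z(x)$. Take $U$ fixing $\omega$. The orbit $Ux$ is compact and open among the elements of $J(\A_f)$ with characteristic polynomial $\pp$. So we may choose $\phi$ restricting to its indicator function there. By the Hasse norm theorem for $K/F$, only the $H(\Q)$-orbit of $x$ contributes to $\cX_\vartheta(\pp,\phi)$. By (\ref{unfold}), $\hat\omega(\cX_\vartheta(\pp,\phi))\neq0$.

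By Proposition \ref{basic}(1), this cycle is defined over $\kk(\vartheta)\cong K$, and its trace to $\kk$ is $\cX(\pp,\phi)$. The newform of $\mu$ and its base change to $F$ both have analytic rank one, and $[F:\Q]$ is odd. So $A_\mu(\Q)$ and $A_\mu(F)$ both have rank $\dim A_\mu$, by \cite{KL} and \cite[Theorem A]{Zha}. It follows that $A_\mu(K)\otimes\Q=A_\mu(\kk)\otimes\Q$. Hence
\[
\hat\omega(\cX(\pp,\phi))=3\,\hat\omega(\cX_\vartheta(\pp,\phi))\ne0,
\]
and Lemma \ref{onto} gives (1).

Finally let $F$ be cyclic, cut out by a cubic Dirichlet character $\chi$. Then $L(1/2,\mu\otimes\rho_F)=|L(1/2,\mu\chi)|^2$. After a quadratic twist we may choose $\mu_0$ with root number $-1$. Let $p$ be a large prime split in $\kk$. Let $\mu$ run over the twists of $\mu_0$ by the finite order characters of the anticyclotomic $\Z_p$-extension. These all have root number $-1$. By Rohrlich \cite{Roh} for class number one, and Jia \cite{Jia} in general, all but finitely many $L(s,\mu)$ have a simple zero.

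For large $p$, the character $\mu_0\chi$ is nontrivial modulo $p$ at each nonsplit place where it ramifies. It is not self-dual modulo $p$, because $\chi^2\ne1$. Under these two hypotheses Hsieh \cite[Theorem B]{Hsi} proves that its anticyclotomic Katz $p$-adic $L$-function has Iwasawa $\mu$-invariant zero. In particular this power series in one variable is nonzero. So $L(1/2,\mu\chi)\ne0$ for all but finitely many of our $\mu$. \qed

\medskip

In the theorem of Gross, Kohnen and Zagier, every newform of analytic rank one contributes to the generating series. We expect the same here.

\begin{Conj}
If $L(s,\mu)$ has a simple zero at $s=1/2$, then the $\mu$-component of $\cF_\Phi$ is nonzero for some $\Phi$.
\end{Conj}

By Theorem \ref{C}, this is equivalent to the existence of one totally real cubic field $F$ with $L(1/2,\mu\otimes\rho_F)\ne0$.

\begin{thebibliography}{99}

\bibitem{BHLS1} P.~Baki\'c, A.~Horawa, S.~D.~Li-Huerta, and N.~Sweeting. Global long root $A$-packets for $\mathsf G_2$: the dihedral case. arXiv:2405.17375.

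\bibitem{BHLS2} P.~Baki\'c, A.~Horawa, S.~D.~Li-Huerta, and N.~Sweeting. Gross's conjecture: the dihedral case. arXiv:2510.03476.

\bibitem{BGS} J.-M.~Bismut, H.~Gillet, and C.~Soul\'e. Complex immersions and Arakelov geometry. In \emph{The Grothendieck Festschrift I}. Birkh\"auser, 1990.

\bibitem{Bor} R.~Borcherds. The Gross--Kohnen--Zagier theorem in higher dimensions. \emph{Duke Math. J.} 97, 1999.

\bibitem{BW} A.~Borel and N.~Wallach. \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}. Amer. Math. Soc., second edition, 2000.

\bibitem{Bra} R.~Branchereau. The Kudla--Millson form via the Mathai--Quillen formalism. arXiv:2211.10341.

\bibitem{BF} J.~Bruinier and J.~Funke. On two geometric theta lifts. \emph{Duke Math. J.} 125, 2004.

\bibitem{BHKRY} J.~Bruinier, B.~Howard, S.~Kudla, M.~Rapoport, and T.~Yang. Modularity of generating series of divisors on unitary Shimura varieties I, II. \emph{Ast\'erisque} 421, 2020.

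\bibitem{ES} S.~Ehlen and S.~Sankaran. On two arithmetic theta lifts. \emph{Compos. Math.} 154, 2018.

\bibitem{Fal} G.~Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. \emph{Invent. Math.} 73, 1983.

\bibitem{FM} J.~Funke and J.~Millson. Cycles with local coefficients for orthogonal groups and vector-valued Siegel modular forms. \emph{Amer. J. Math.} 128, 2006.

\bibitem{GGS} W.~T.~Gan, B.~Gross, and G.~Savin. Fourier coefficients of modular forms on $G_2$. \emph{Duke Math. J.} 115, 2002.

\bibitem{GQT} W.~T.~Gan, Y.~Qiu, and S.~Takeda. The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula. \emph{Invent. Math.} 198, 2014.

\bibitem{GS} W.~T.~Gan and G.~Savin. On minimal representations definitions and properties. \emph{Represent. Theory} 9, 2005.

\bibitem{GR} S.~Gelbart and J.~Rogawski. $L$-functions and Fourier--Jacobi coefficients for the unitary group $U(3)$. \emph{Invent. Math.} 105, 1991.

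\bibitem{GKZ} B.~Gross, W.~Kohnen, and D.~Zagier. Heegner points and derivatives of $L$-series II. \emph{Math. Ann.} 278, 1987.

\bibitem{GrS} B.~Gross and G.~Savin. Motives with Galois group of type $G_2$: an exceptional theta-correspondence. \emph{Compositio Math.} 114, 1998.

\bibitem{HKS} M.~Harris, S.~Kudla, and W.~Sweet. Theta dichotomy for unitary groups. \emph{J. Amer. Math. Soc.} 9, 1996.

\bibitem{H1} B.~Howard. Complex multiplication cycles and Kudla--Rapoport divisors. \emph{Ann. of Math.} 176, 2012.

\bibitem{H2} B.~Howard. Complex multiplication cycles and Kudla--Rapoport divisors II. \emph{Amer. J. Math.} 137, 2015.

\bibitem{Hsi} M.-L.~Hsieh. On the $\mu$-invariant of anticyclotomic $p$-adic $L$-functions for CM fields. \emph{J. Reine Angew. Math.} 688, 2014.

\bibitem{Jia} H.~Jia. On $L$-functions of Hecke characters and anticyclotomic towers. arXiv:2412.05867.

\bibitem{Kaz} D.~Kazhdan. The minimal representation of $D_4$. In \emph{Operator algebras, unitary representations, enveloping algebras, and invariant theory}. Birkh\"auser, 1990.

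\bibitem{KL} V.~Kolyvagin and D.~Logachev. Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties. \emph{Leningrad Math. J.} 1, 1990.

\bibitem{Kud} S.~Kudla. Splitting metaplectic covers of dual reductive pairs. \emph{Israel J. Math.} 87, 1994.

\bibitem{KM} S.~Kudla and J.~Millson. Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables. \emph{Publ. Math. IH\'ES} 71, 1990.

\bibitem{LL} J.-P.~Labesse and R.~Langlands. $L$-indistinguishability for $\SL(2)$. \emph{Canad. J. Math.} 31, 1979.

\bibitem{LS} J.-S.~Li and B.~Sun. Low degree cohomologies of congruence groups. \emph{Sci. China Math.} 62, 2019.

\bibitem{Liu} Y.~Liu. Fourier--Jacobi cycles and arithmetic relative trace formula. \emph{Camb. J. Math.} 9, 2021.

\bibitem{MQ} V.~Mathai and D.~Quillen. Superconnections, Thom classes, and equivariant differential forms. \emph{Topology} 25, 1986.

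\bibitem{McG} W.~McGraw. The rationality of vector valued modular forms associated with the Weil representation. \emph{Math. Ann.} 326, 2003.

\bibitem{P1} A.~Pollack. The Fourier expansion of modular forms on quaternionic exceptional groups. \emph{Duke Math. J.} 169, 2020.

\bibitem{P2} A.~Pollack. Automatic convergence and arithmeticity of modular forms on exceptional groups. arXiv:2408.09519.

\bibitem{Raum} M.~Raum. The geometric unitary Kudla conjecture. arXiv:2603.04282.

\bibitem{Rog} J.~Rogawski. The multiplicity formula for $A$-packets. In \emph{The zeta functions of Picard modular surfaces}. CRM, Montr\'eal, 1992.

\bibitem{Roh} D.~Rohrlich. On $L$-functions of elliptic curves and anticyclotomic towers. \emph{Invent. Math.} 75, 1984.

\bibitem{Ser} J.-P.~Serre. Quelques applications du th\'eor\`eme de densit\'e de Chebotarev. \emph{Publ. Math. IH\'ES} 54, 1981.

\bibitem{Tsi} J.~Tsimerman. The Andr\'e--Oort conjecture for $\mathcal A_g$. \emph{Ann. of Math.} 187, 2018.

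\bibitem{Vig} M.-F.~Vign\'eras. S\'eries th\^eta des formes quadratiques ind\'efinies. In \emph{Modular functions of one variable VI}, Lecture Notes in Math. 627. Springer, 1977.

\bibitem{Xue} H.~Xue. Arithmetic theta lifts and the arithmetic Gan--Gross--Prasad conjecture for unitary groups. \emph{Duke Math. J.} 168, 2019.

\bibitem{Yang} T.~Yang. Theta functions and Hecke $L$-functions. \emph{J. Reine Angew. Math.} 485, 1997.

\bibitem{YZZ} X.~Yuan, S.-W.~Zhang, and W.~Zhang. \emph{The Gross--Zagier formula on Shimura curves}. Ann. of Math. Studies 184. Princeton University Press, 2013.

\bibitem{Zha} S.-W.~Zhang. Heights of Heegner points on Shimura curves. \emph{Ann. of Math.} 153, 2001.

\end{thebibliography}

\end{document}
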